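\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{assumption}{Curvature Assumption}
\newtheorem*{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\M}{\mathcal M}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\lc}{\lesssim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Bounds and counterexamples for singular maximal functions near $L^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lacunary maximal operators generated by isotropic dilations of a curved hypersurface are shown to be of weak type $L\log\log\log L$, but not of weak type $(1,1)$. In particular, the lacunary spherical means of an integrable function can diverge almost everywhere. For the maximal function and the Hilbert transform along a parabola, and for many other nonisotropic examples, we show that the $L\log\log L$ theorem of Seeger, Tao and Wright is sharp.
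\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a smooth embedded hypersurface in $\R^d$, $d\ge2$, with surface measure $d\sigma$ and Gaussian curvature $K$. Put $\mu=\chi\,d\sigma$ with $\chi\in C_0^\infty(\Sigma)$. The following hypothesis is in force throughout.

\begin{assumption}
The function $\log|K|$ is locally integrable on $\Sigma$.
\end{assumption}

Fix a real $d\times d$ matrix $P$ with spectrum in the open right half plane. Write $\delta_k=2^{kP}$, let $\mu_k$ be the image of $\mu$ under $\delta_k$, and set
\[
\M f(x)=\sup_{k\in\mathbb Z}|\mu_k*f(x)|.
\]
The model cases are the lacunary spherical maximal function and the maximal function along a parabola.

Both model operators are bounded on $L^p$ for $p>1$; see \cite{Ca,SW}. The question of weak type $(1,1)$ goes back to Stein and Wainger \cite{SW}; for its recent status in the spherical case see \cite{RS,LLWW}. Christ and Stein \cite{CS} obtained an $L\log L$ estimate, and Christ \cite{Ch} proved bounds from Hardy spaces to $L^{1,\infty}$. Seeger, Tao and Wright \cite{STW} proved a weak type $L\log\log L$ inequality for every $P$, provided that $K$ has no zero of infinite order. For the sphere with $P=I$, Cladek and Krause \cite{CK} improved this to
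\[
L\log\log\log L\,(\log\log\log\log L)^{1+\eps},
\]
and removed the last factor for characteristic functions. In the other direction, weak type $(1,1)$ has recently been disproved for some specially constructed measures with Fourier decay \cite{Z,CHW}. Those measures are not smooth densities on hypersurfaces.

\begin{definition}
Let $\Phi:[0,\infty)\to[0,\infty)$ be convex with $\Phi(0)=0$. An operator $T$ is of weak type $\Phi(L)$ if, for some $C$ and all $f$ and $\alpha>0$,
\[
|\{|Tf|>\alpha\}|\le\int\Phi(C|f|/\alpha)\,dx .
\]
Weak type $L\log\log\log L$ refers to $\Phi(t)=t\log\log\log(100+t)$.
\end{definition}

Our first result improves the main theorem of \cite{STW} for isotropic dilations. For the sphere it also improves the bound of \cite{CK}.

\begin{theorem}
If $P$ is a multiple of the identity, then $\M$ is of weak type $L\log\log\log L$.
\end{theorem}

Some loss over $L^1$ is unavoidable.

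\begin{theorem}
If $P$ is a multiple of the identity and $\mu\ne0$, then $\M$ is not of weak type $(1,1)$.
\end{theorem}

The restriction on $P$ in Theorem 1.1 is also needed.

\begin{theorem}
Suppose that $\mu\neq0$ and that two eigenvalues of $P$ have different real parts. If $\M$ is of weak type $\Phi(L)$, then $\Phi(t)\ge c\,t\log\log t$ for some $c>0$ and all large $t$.
\end{theorem}

\begin{corollary}
(i) Let $\int d\mu=0$ and $Tf=\sum_k\mu_k*f$. Suppose that near some point other than the origin the kernel of $T$ is a nonvanishing smooth density on a hypersurface with nonzero Gaussian curvature. Then Theorems 1.2 and 1.3 hold for $T$ in place of $\M$.

(ii) Let $\mu\ge0$. In the situation of Theorem 1.2 take $\Phi(t)=t$. In that of Theorem 1.3 take any $\Phi$ with $\liminf_{t\to\infty}\Phi(t)/(t\log\log t)=0$. Then there is $f\ge0$ with $\Phi(f)\in L^1_{\rm loc}$ and $\limsup_{k\to-\infty}\mu_k*f=\infty$ almost everywhere.
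\end{corollary}

\subsection*{1.5 Remarks and examples}\

\textbf{1.5.1.} The hypothesis of \cite{STW} makes a negative power of $|K|$ locally integrable \cite[(5.6)]{STW}, so it implies ours. Ours also allows infinitely flat points, as on the graph of $1+\exp(-|u|^{-a})$ in $\R^2$ with $0<a<1$.

\textbf{1.5.2.} In every dimension $d\ge2$, the lacunary spherical means converge almost everywhere for functions locally in $L\log\log\log L$, by Theorem 1.1 and the usual density argument. They diverge almost everywhere for some $f\in L^1(\R^d)$: multiply the function in Corollary 1.4 (ii) by $e^{-|x|}$.

\textbf{1.5.3.} The operators
\[
\sup_{r>0}\frac1r\int_0^r|f(x_1-t,x_2-t^2)|\,dt,\qquad
\text{p.v.}\int f(x_1-t,x_2-t^2)\,\frac{dt}t
\]
are of weak type $L\log\log L$ by \cite{STW}. By Theorem 1.3 and Corollary 1.4 this is optimal, and neither is of weak type $(1,1)$.

\textbf{1.5.4.} Let $P$ be diagonalizable over $\R$ and let $\mu\neq0$ be as in \cite{STW}. Then $\M$ is never of weak type $(1,1)$, and the $L\log\log L$ bound for $\M$ can be improved if and only if $P$ is scalar. We do not determine the optimal class for scalar $P$. Our proof of Theorem 1.1 uses positivity and does not cover $T$.

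\medskip
The paper is arranged as follows. Theorem 1.1 is proved in \S\S2--3. From \cite{STW} we take the notion of thickness and the division of the radii into three ranges, handled by an exceptional set, in $L^1$ and in $L^2$. Plates at doubly exponential scales come from \cite{CK}. We add Lemma 2.3 and a one-sided telescoping inequality. In \S4 we construct densities whose projections are concentrated in prescribed directions. This uses a Kakeya construction of the type studied by Keich \cite{K}, and gives a version for measures of Falconer's digital sundial \cite{F}. Theorems 1.3 and 1.2 are proved in \S5 and \S6, and the corollary in \S7. The idea in \S6 of keeping only directions aligned with one family of surfaces is related to Mattila's example \cite{M} on Favard length.

We write $x=(x',x_d)$ and denote balls by $\B(x,r)$. For a smooth function $\psi$ on $\R^{d-1}$, which we may take compactly supported, we put $\Gamma(u)=(u,\psi(u))$.

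\section{Plates and exceptional sets}

In \S\S2--3 we have $P=\kappa I$, and $R$ runs through the numbers $2^{\kappa k}$. A \emph{patch with parameter} $B\ge2$ is a ball $U\subset\R^{d-1}$, of radius between $1/B$ and $1$, for which there are a matrix $H$ and a number $\beta\ge1/B$ with
\[
|Hv|\ge\beta|v|\ \text{ for all }v,\qquad \|\psi''(u)-H\|\le\beta/4\ \text{ for }u\in2U.
\]
All patches lie in a fixed bounded set. Implicit constants may depend on this set and on $d,\kappa,\psi$, but not on $B$. Put $\Psi(u,w')=\psi(u)-\psi(u-w')$. With $e=Hw'/|Hw'|$, differentiation in $u$ gives
\[
\partial_e\Psi(u,w')\ge\tfrac34\beta|w'|\qquad\text{if }u,\ u-w'\in2U. \tag{2.1}
\]
Let $\sigma_R[a]$ be the image of $a(u)\,du$ under $u\mapsto R\Gamma(u)$. The first lemma is a variant of \cite[Lemma 2.5]{STW}.

\begin{lemma}
Let $a_1,a_2$ be supported in $U$, bounded by $1$, and Lipschitz with constant $\Lambda\ge B$. The convolution of $\sigma_R[a_1]$ with the reflection of $\sigma_R[a_2]$ has a density $G$, supported in $\{|w|\lc R\}$, with
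\[
|G(w)|\lc BR^{1-d}|w|^{-1},\qquad |\nabla G(w)|\lc B^2\Lambda R^{1-d}|w|^{-2}.
\]
If $\Lambda=B$, then $|\widehat{\sigma_R[a_1]}(\xi)|\lc B^{3/2}|R\xi|^{-1/4}$.
\end{lemma}

\begin{proof}
By scaling take $R=1$. The convolution is the image of $a_1(u)a_2(u-w')\,du\,dw'$ under $(u,w')\mapsto(w',\Psi(u,w'))$. It is therefore carried by $\{|w_d|\lc|w'|\lc1\}$. Near a given $w'\neq0$, (2.1) provides a fixed unit vector $e$ with $\partial_e\Psi\gtrsim|w'|/B$. Write $u=se+u^\perp$ and solve $\Psi(u,w')=w_d$ for $s=s(u^\perp,w)$. Then
\[
G(w)=\int\frac{a_1(u)a_2(u-w')}{\partial_e\Psi(u,w')}\Big|_{s=s(u^\perp,w)}du^\perp .
\]
The bounds for $G$ follow, since $|\nabla_ws|\lc B/|w'|$, $|\nabla_u\partial_e\Psi|\lc|w'|$ and $|\nabla_{w'}\partial_e\Psi|\lc1$. For $\Lambda=B$ they imply $\|G(\cdot+h)-G\|_1\lc B^3|h|^{1/2}$. Taking $a_2=\overline{a_1}$ gives the last assertion.
\end{proof}

Fix $0\le f\in L^1$ and $\alpha>0$. Let $\Omega$ be the open set where the uncentered Hardy--Littlewood maximal function of $f$ exceeds $\alpha$. Thus $|\Omega|\lc\|f\|_1/\alpha$, and $f\le\alpha$ almost everywhere off $\Omega$. For $0<\delta\le r$ define plates and their densities by
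\begin{gather*}
\Pi(u;r,\delta)=\{w:|w'|_\infty\le r,\ |w_d-\nabla\psi(u)\cdot w'|\le C_1\delta\},\\
D(y,u;r,\delta)=\delta^{-1}\int_{\Pi(u;r,\delta)}f(y+w)\,dw .
\end{gather*}
Here $C_1$ is a large constant; in particular $\B(0,\delta)\subset\Pi(u;r,\delta)$. Let $C_*$ be much larger than $C_1$. For $y\in\Omega$ let $l(y)$ be the power of $2$ with $l(y)\le\dist(y,\Omega^c)/C_*<2l(y)$. Then
\begin{gather*}
\int_{\B(y,r)}f\lc\alpha r^d\quad\text{for }r\ge l(y),\tag{2.2}\\
\tilde y\in\Omega\ \text{ and }\ l(y)/4\le l(\tilde y)\le2l(y)\quad\text{if }|y-\tilde y|\le C_*l(y)/2.\tag{2.3}
\end{gather*}
For all $y,\tilde y\in\Omega$ we have $l(\tilde y)\le2l(y)+|y-\tilde y|$.

\begin{lemma}
Let $0<\delta\le r\le l$, $r^2\le\delta l$ and $t>0$. Consider all points $y+R\Gamma(u)+v$, with $R$ varying, such that
\[
l(y)=l\le R,\qquad u\in U,\qquad |v|\le\delta,\qquad D(y,u;r,\delta)>tR^{d-1}.
\]
They lie in a set of measure $\lc t^{-1}\int_{\{l/4\le l(y)\le2l\}}f$.
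\end{lemma}

\begin{proof}
Cover $U$ by $O((r/\delta)^{d-1})$ cubes $\omega$ with side $\delta/r$ and centers $u_\omega$. For each $\omega$, tile $\R^d$ by translates $\pi$ of $\Pi(u_\omega;r,\delta)$. If $y\in\pi$ and $u\in\omega$, then $y+\Pi(u;r,\delta)$ lies in a fixed concentric dilate $\pi^*$ of $\pi$. So only tiles meeting $\{l(y)=l\}$ matter, and for each of them only radii $R\ge l$ with $R^{d-1}<(\delta t)^{-1}\int_{\pi^*}f$.

For $w\in\Pi(u_\omega;r,\delta)+\B(0,\delta)$ and $u\in\omega$, Taylor's formula and $r^2\le\delta R$ give
\[
w+R\Gamma(u)=R\Gamma(u+w'/R)+O(\delta)e_d,\qquad |u+w'/R-u_\omega|\lc\delta/r.
\]
Hence $\pi+R\Gamma(\omega)+\B(0,\delta)$ has measure $\lc\delta(R\delta/r)^{d-1}$. The sum over the relevant $R$ is $\lc t^{-1}(\delta/r)^{d-1}\int_{\pi^*}f$. Now sum over $\pi$, using (2.3) and the bounded overlap of the $\pi^*$, and then over $\omega$.
\end{proof}

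The next lemma says that a bound for plates of thickness $\delta$ controls incidences at every finer resolution. Put $C_0=1+\|\nabla\psi\|_\infty$.

\begin{lemma}
Let $0<\rho\le\delta\le r\le R/B$ and $r^2\le\delta R$. Fix $y$. Suppose each point of $S\subset U$ is within $\delta/r$ of some $u^*$ with $D(y,u^*;r,\delta)\le T$. Put
\[
E_w=\{u\in S:|w_d-R\Psi(u,w'/R)|\le C_0\rho\}.
\]
Then $|E_w|\lc B\rho/|w|$ for $\delta<|w|\le r$, and
\[
\int_{\delta<|w|\le r}f(y+w)|E_w|\,dw\lc B\rho T .
\]
\end{lemma}

\begin{proof}
There is a direction in which every line meets $E_w$ in length $\lc B\rho/|w|$. This is trivial if $|w|\le4C_0\rho$. Otherwise $E_w\ne\emptyset$ forces $|w'|\approx|w|$, and (2.1) applies. The first assertion follows. Moreover, the $\delta/|w|$-neighborhood $E_w^+$ of $E_w$ meets each such line that hits $E_w$ in length at least $\delta/|w|$. Therefore
\[
|E_w|\lc B(\rho/\delta)|E_w^+|. \tag{2.4}
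\]

Let $u\in E^+_w$. Since $|w|^2/R\le\delta$, the point $w$ lies in the slab
\[
V_u=\{v:|v_d-\nabla\psi(u)\cdot v'|\le C_2\delta\},
\]
where $C_2$ depends only on $\psi$. Also, $u$ is within $2\delta/|w|$ of one of the points $u^*$. If $C_1\ge C_2+2\|\psi''\|_\infty$, then $V_u\cap\B(0,|w|)\subset\Pi(u^*;r,\delta)$. Hence
\[
\int_{V_u\cap\B(0,|w|)}f(y+v)\,dv\le T\delta .
\]
The left side is nondecreasing in $|w|$. So, for fixed $u$, the integral of $f(y+w)$ over all $w\in V_u$ satisfying this inequality is at most $T\delta$. Integrating over $u$, which stays in a bounded set, gives $\int f(y+w)|E_w^+|\,dw\lc T\delta$. Now use (2.4).
\end{proof}

\section{A stopping time argument for the maximal function}

Let $\phi\ge0$ be smooth, even and supported in $\B(0,1/100)$, with $\int\phi=1$. Put $\phi_\rho=\rho^{-d}\phi(\cdot/\rho)$. For $y\in\Omega$ set
\[
\eps_i=2^{-2^i},\qquad \rho_i=\rho_i(y)=\eps_il(y),\qquad i\ge0,
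\]
so that $\rho_i^2=\rho_{i+1}l(y)$. For $F$ vanishing off $\Omega$, let $F^\flat(x)=\int F(y)\phi_{\rho_0(y)}(x-y)\,dy$. By (2.2) and (2.3), $(f\one_\Omega)^\flat\lc\alpha$.

\begin{proposition}
Let $U$ be a patch with integer parameter $B$. Let $0\le\chi_U\le1$ be supported in $U$ and Lipschitz with constant $B$. Suppose that $0\le F\le f\one_\Omega$ and $F\le2^{2^B}\alpha$. Then there are a set $X$ and functions $L_R,Q_R$ such that, almost everywhere off $\Omega\cup X$,
\[
\sigma_R[\chi_U]*F\le\sigma_R[\chi_U]*F^\flat+L_R+Q_R ,
\]
and
\[
|X|\lc B^{-d}\frac{\|f\|_1}\alpha,\quad
\sum_R\|L_R\|_1\lc\log B\,\|\chi_U\|_1\|F\|_1,\quad
\sum_R\|Q_R\|_2^2\lc B^{-2d}\alpha\|f\|_1 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem 1.1, assuming the proposition]
By a partition of unity and rotations, it suffices to treat $f\ge0$ and the measure $du$ on a compact piece $\Gamma(U_0)$ of a graph, with $\log|\det\psi''|$ integrable near $U_0$.

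For $m\ge0$ consider the part of $U_0$ where $|\det\psi''|/\|\det\psi''\|_\infty\in(2^{-m-1},2^{-m}]$. Cover it by the middle halves of a boundedly overlapping family $\mathcal U_m$ of balls of radius $c2^{-m}$ centered in it. If $c$ is small and $j_0$ is large, these balls are patches with any parameter $B\ge2^{m+j_0}$, and $|\det\psi''|\approx2^{-m}$ on them. Choose $\chi_U$ as in the proposition and equal to $1$ on $\frac12U$. Then $\sum\chi_U\ge1$ almost everywhere on $U_0$, and
\[
\#\mathcal U_m\lc2^{m(d-1)},\qquad \sum_m(1+m)\sum_{U\in\mathcal U_m}\|\chi_U\|_1<\infty. \tag{3.1}
\]
The second bound is where the curvature assumption enters.

Write $f\one_\Omega=\sum_{j\ge0}F_j$, where $F_j$ is the restriction to the set on which $j$ is the least index with $f\le2^{2^{2^j}}\alpha$. Apply the proposition to each $U\in\mathcal U_m$ and each $F_j$, with $B=2^{m+j+j_0}$. The terms containing $F_j^\flat$, together with the contribution of $f\one_{\Omega^c}$, add up to $O(\alpha)$.

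By (3.1), $\sum_{m,j}\#\mathcal U_m\,B^{-d}<\infty$. So all the exceptional sets have total measure $\lc\|f\|_1/\alpha$. The sum of all the functions $(\sum_R|Q_R|^2)^{1/2}$ has $L^2$ norm $\lc(\alpha\|f\|_1)^{1/2}$. The sum of all the $|L_R|$ has integral
\[
\lc\sum_j(1+j)\|F_j\|_1\lc\int f\log\log\log(100+f/\alpha).
\]
Chebyshev's inequality gives the required bound for $|\{\M f>C\alpha\}|$.
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
Put $A=4d+10$, $N=B+1$ and $n=2^{B+2}$, so that $\rho_{N+1}=2^{-n}l(y)$. Suppressing $R$ in the notation, define
\[
\A_i[a](z)=\int F(y)\,\big(\sigma_R[a(y,\cdot)]*\phi_{\rho_i(y)}\big)(z-y)\,dy
\]
for weights $a(y,u)$. These operators preserve positivity.

\emph{Regularization.} Points with $l(y)>R$ contribute to $\sigma_R[\chi_U]*F$ only inside $\Omega$. Let $F_l=F\one_{l(y)=l}$. Off $\Omega$ we then have
\[
\sigma_R[\chi_U]*F=\A_{N+1}[\chi_U\one_{l(y)\le R}]+e_R,\qquad
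e_R=\sum_{l\le R}\sigma_R[\chi_U]*(F_l-\phi_{2^{-n}l}*F_l).
\]
By Lemma 2.1 the multiplier acting on $F_l$ is $O(B^{3/2}2^{-n/4}(l/R)^{1/4})$. Schur's test gives
\[
\sum_R\|e_R\|_2^2\lc B^32^{-n/2}\|F\|_2^2\le B^32^{-2^B}\alpha\|f\|_1. \tag{3.2}
\]

\emph{Stopping.} Define
\begin{gather*}
D_i(y,u)=D(y,u;\rho_i,\rho_{i+1}),\qquad D^*=\max_{0\le i\le N}D_i,\qquad T_R=B^{-A}\alpha R^{d-1},\\
\Theta(y)=\max\Big\{r^{-1}\int_{\B(y,r)}f:\ r=2^{-m}l(y),\ 0\le m\le n\Big\},\\
Y_R=\{y\in\Omega: B^Al(y)\le R,\ \Theta(y)\le n^2\alpha R^{d-1}\}.
\end{gather*}
For $0\le i\le N$ let
\begin{gather*}
h_i(y,u)=\big(1-\eps_i^{-1}\dist(u,\{u^*:D_i(y,u^*)\le T_R\})\big)_+,\\
a_i(y,u)=\one_{Y_R}(y)\chi_U(u)\prod_{j\le i}h_j(y,u).
\end{gather*}
The $a_i$ decrease with $i$, and $a_i$ is Lipschitz in $u$ with constant $O(B/\eps_i)$. If $l(y)\le R$ and $a_N(y,u)\ne\chi_U(u)$, then one of the following holds:
\begin{enumerate}
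\item[(a)] $\Theta(y)>n^2\alpha R^{d-1}$, or $D^*(y,u)>B^A\alpha R^{d-1}$;
\item[(b)] $l(y)\le R<B^Al(y)$, or $B^{-A}\alpha<R^{1-d}D^*(y,u)\le B^A\alpha$.
\end{enumerate}
Apply Lemma 2.2 with $r=\delta=2^{-m}l$ and with $(r,\delta)=(\rho_i,\rho_{i+1})$, and sum over $l$, $m$ and $i$. It shows that the contributions of (a) to $\A_{N+1}$, for all $R$, vanish off a set $X$ with
\[
|X|\lc(n^{-1}+B^{1-A})\|f\|_1/\alpha .
\]
A pair $(y,u)$ satisfies (b) for only $O(\log B)$ radii. So we may take $L_R=\A_{N+1}[\chi_U\one_{\rm(b)}]$.

It remains to treat $\A_{N+1}[a_N]$. Put $\Delta_i=\A_{i+1}[a_i]-\A_i[a_i]$. Then
\[
\A_{N+1}[a_N]=\A_0[a_0]+\sum_{i=0}^N\Delta_i-\sum_{i=1}^N\A_i[a_{i-1}-a_i]
\le\sigma_R[\chi_U]*F^\flat+\sum_{i=0}^N\Delta_i ,
\]
because the subtracted terms are nonnegative. Take $Q_R=e_R+\sum_i\Delta_i$. By (3.2) and the Cauchy--Schwarz inequality in $i$, it suffices to prove
\[
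\sum_R\|\Delta_i\|_2^2\lc B^{3-A/2}\alpha\|f\|_1. \tag{3.3}
\]

Write $\vartheta_y=\phi_{\rho_{i+1}(y)}-\phi_{\rho_i(y)}$ and $\tilde y=y+w$. Then $\|\Delta_i\|_2^2=\iint F(y)F(\tilde y)I(y,w)\,dw\,dy$, where
\[
I(y,w)=\iint a_i(y,u)a_i(\tilde y,\tilde u)\,(\vartheta_y*\vartheta_{\tilde y})\big(w-R\Gamma(u)+R\Gamma(\tilde u)\big)\,d\tilde u\,du .
\]
We fix $y$ and sum over the radii with $y\in Y_R$. From now on $l$ and $\rho_j$ are evaluated at $y$.

\emph{Distant pairs.} Let $|w|>\rho_0$. Then $l(\tilde y)\le5|w|$, so $\vartheta_y*\vartheta_{\tilde y}$ is supported in $\B(0,|w|/2)$. Since $\vartheta_y$ has mean zero, Lemma 2.1 gives
\[
|I(y,w)|\lc\rho_i\,B^3\eps_i^{-1}R^{1-d}|w|^{-2}=B^3lR^{1-d}|w|^{-2},
\]
and $I(y,w)=0$ unless $|w|\lc R$. By (2.2),
\[
\int_{|w|>\rho_0}F(y+w)|I(y,w)|\,dw\lc B^3\alpha(l/R)^{1/2}.
\]
The sum over $R\ge B^Al$ is $O(B^{3-A/2}\alpha)$.

\emph{Close pairs.} Let $|w|\le\rho_0$. By (2.3),
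\[
|\vartheta_y*\vartheta_{\tilde y}|\lc\sum_{m\in\{i,i+1\}}\rho_m^{-d}\one_{\B(0,\rho_m)} .
\]
Integrating in $\tilde u$ bounds the $m$th contribution to $|I|$ by $CR^{1-d}\rho_m^{-1}|E_w|$. Here $E_w$ is as in Lemma 2.3, with $\rho=\rho_m$ and $S=\{u:a_i(y,u)>0\}$. We may assume $S\ne\emptyset$.

That lemma applies on each shell $\rho_{j+1}<|w|\le\rho_j$ with $j<m$, since $h_j>0$ on $S$. Summing its second bound over the shells, or its first bound over dyadic annuli, gives
\[
\rho_m^{-1}\int_{\rho_m<|w|\le\rho_0}f(y+w)|E_w|\,dw\lc B^2\min\{T_R,n\Theta(y)\}.
\]
On the remaining ball we use $|E_w|\lc1$ and
\[
\rho_m^{-1}\int_{\B(y,\rho_m)}f\lc\min\{T_R,\Theta(y)\}.
\]
The bound by $T_R$ holds for $m\ge1$ because some plate of level $m-1$ has density at most $T_R$. For $m=0$ it follows from (2.2) and $B^Al\le R$.

The close pairs therefore contribute
\[
\lc B^2\sum_{R:\,y\in Y_R}\min\{B^{-A}\alpha,\ nR^{1-d}\Theta(y)\}.
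\]
In this sum $nR^{1-d}\Theta(y)\le n^3\alpha$. So the first entry is the smaller one for only $O(\log n)=O(B)$ radii, and the other terms form a geometric series. The total is $O(B^{3-A}\alpha)$. Integration against $F(y)\,dy$ proves (3.3).
\end{proof}

\section{Densities with concentrated projections}

A \emph{bump} is a probability density $\nu\in C_0^\infty(\R^d)$. For a nonzero linear functional $\ell$, let $\nu_\ell$ be the density of the image of $\nu$ under $\ell$. For $\xi\in\R^{d-1}$ put $\ell_\xi(w)=w_d-\xi\cdot w'$ and $\nu_\xi=\nu_{\ell_\xi}$.

Let $t_1\le t_2\le\cdots$ satisfy $t_{j+1}-t_j\le\gamma_j$, where $\gamma_j$ is nonincreasing. With independent fair digits $\omega_j\in\{0,1\}$, put
\[
X=\sum_{j\ge1}\omega_j2^{-j},\qquad Y=\sum_{j\ge1}\omega_j2^{-j}t_j .
\]
Let $W$ be independent of the digits, with a fixed smooth density supported in the unit ball.

\begin{lemma}
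Let $e,e^*$ be unit vectors, and let $\nu$ be the density of $Xe+Ye^*+2^{-N}W$. There is a function $\mathcal E\geq 0$ on $\R$ such that, whenever $\ell(e^*)=1$ and $t=-\ell(e)$,
\begin{gather*}
|\supp\nu_\ell|\lc\gamma_j+2^{j-N}|\ell|\quad\text{if }t_j\le t\le t_{j+1},\\
\|\nu_\ell\|_2^2\lc\mathcal E(t).
\end{gather*}
For every measurable $J\subset\R$,
\[
\int_J\mathcal E\lc|J|+\sum_{j\le N}\min\Big\{1,\frac{\gamma_j+2^{j-N}}{\dist(t_j,J)}\Big\}.
\]
\end{lemma}

\begin{proof}
We have $\ell(Xe+Ye^*)=Y-tX=\sum_i\omega_i2^{-i}(t_i-t)$. For $t\in[t_j,t_{j+1}]$, the terms with $i>j$ add up to at most $2^{1-j}\gamma_j$. The first $j$ digits take $2^j$ values. This proves the support bound.

Since $|\ell|\ge1$, the density of $\ell(2^{-N}W)$ is at most a constant times an average of translates of $2^N\one_{[0,2^{-N}]}$. So the $L^2$ bound holds with
\[
\mathcal E(t)=2^N\,\mathbb P(|\Delta Y-t\Delta X|\le2^{-N}),
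\]
where $\Delta$ denotes the difference of two independent copies. With probability $2^{-j}$ their digits first differ at place $j$. The cases $j>N$ contribute at most $|J|$ to $\int_J\mathcal E$.

Given $j\le N$, we have $|\Delta Y-t_j\Delta X|\le2^{1-j}\gamma_j$ and $|\Delta X|=2^{-j}\zeta$. Here $\zeta$ is a sum of two independent uniform variables on $[0,1]$, so its density at $x$ is at most $x$. The set of $t\in J$ with $|\Delta Y-t\Delta X|\le2^{-N}$ has measure at most $2^{1+j-N}/\zeta$. It is empty unless
\[
\zeta\le\zeta_j:=(2\gamma_j+2^{j-N})/\dist(t_j,J).
\]
This $j$ thus contributes at most $2\E[\zeta^{-1}\one_{\zeta\le\zeta_j}]\lc\min\{1,\zeta_j\}$.
\end{proof}

\begin{proposition}
Let $V\subset\R^{d-1}$ be a ball and let $F\subset V$ be measurable. For every $\eps>0$ there are a bump $\nu$ and a set $\mathcal N$ with $|\mathcal N|\le\eps$ such that
\[
|\supp\nu_\xi|\le\eps\quad(\xi\in F\setminus\mathcal N),\qquad
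\|\nu_\xi\|_2^2\le\eps\quad(\xi\in V\setminus(F\cup\mathcal N)).
\]
\end{proposition}

\begin{proof}
Let $\mathcal F$ be the class of sets $F$ with this property. It is closed under approximation in measure.

\emph{Slabs.} Let $F=\{\xi\in V:\xi\cdot e\in I\}$, with $e\in\R^{d-1}$ a unit vector and $I$ a bounded interval. Let $t_1,\dots,t_{M+1}$ divide $I$ into $M$ equal parts, and let $t_j=t_{M+1}$ for $j>M$. Use Lemma 4.1 with $\gamma_j=|I|/M$, $N=2M$ and $e^*=e_d$. Then $|\supp\nu_\xi|\lc1/M$ on $F$.

For small $\delta$, the integral of $\|\nu_\xi\|_2^2$ over $\{\xi\in V:\dist(\xi\cdot e,I)\ge\delta\}$ is $O(1/\delta)$, uniformly in $M$. Hence $\|\nu_\xi\|_2^2\le\delta^{-2}$ on $V\setminus F$, apart from a set of measure $O(\delta)$. Dilate $\nu$ by $\delta^{-3}$ and take $M\ge\delta^{-4}$. Both quantities become $O(\delta)$, so $F\in\mathcal F$.

\emph{Unions.} Let $\nu^1,\nu^2$ serve for $F_1,F_2$, with exceptional sets $\mathcal N_1,\mathcal N_2$. Choose $y_1,\dots,y_M$ independently with density $\nu^1$, and put
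\[
\nu=M^{-1}\sum_iM^d\nu^2(M(\cdot-y_i)).
\]
Then $|\supp\nu_\xi|\le|\supp\nu^2_\xi|$. Also, $\supp\nu_\xi$ lies in an $O(1/M)$-neighborhood of the compact set $\supp\nu^1_\xi$. For large $M$ its measure is therefore at most $2\eps$ on $F_1\setminus\mathcal N_1$, apart from a set of measure $\eps$. By independence,
\[
\E\|\nu_\xi\|_2^2\le\|\nu^1_\xi\|_2^2+\|\nu^2_\xi\|_2^2\le2\eps
\]
off $F_1\cup F_2\cup\mathcal N_1\cup\mathcal N_2$. By Chebyshev's inequality, some choice of the $y_i$ gives $\|\nu_\xi\|_2^2\le\sqrt\eps$ there, apart from a set of measure $O(\sqrt\eps)$. Thus $F_1\cup F_2\in\mathcal F$.

\emph{General sets.} It suffices to approximate a cube $Q\subset V$ in measure by finite unions of slabs. This is a covering statement of the kind due to Davies \cite{D} and Falconer \cite{F}, and we deduce it by duality.

The set $V\setminus Q$ is a finite union of slabs, so it belongs to $\mathcal F$. Take a corresponding bump $\nu$ and put $O=\{\nu>0\}$. Off a set of measure $\eps$, we have $|\ell_\xi(O)|\le\eps$ for $\xi\notin Q$. By the Cauchy--Schwarz inequality, we have $|\ell_\xi(O)|\ge1/\eps$ for $\xi\in Q$ off the same set. Let $\mathcal C$ be a Poisson process of intensity one on $\R$, and put
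\[
S=\{\xi\in V:\ell_\xi(O)\cap\mathcal C\ne\emptyset\}.
\]
Then $\E|S\triangle Q|\le(\eps+e^{-1/\eps})|V|+\eps$. Since $O$ is open, $S$ is a union of open slabs $\{\xi\in V:|\ell_\xi(w)-c|<r\}$ with $w\in O$ and $c\in\mathcal C$. Finitely many of them exhaust $S$ up to arbitrarily small measure.
\end{proof}

\subsection*{Local coordinates}
Now let $\mu\ne0$. There is a point $x_0\ne0$ of $\Sigma$ at which neither $\chi$ nor $K$ vanishes. Rotate coordinates and multiply $\mu$ by a constant. Then, in a neighborhood $\mathcal O$ of $x_0$, the measure $\mu$ is the image under $\Gamma$ of $\chi_0(u)\,du$, where $\operatorname{Re}\chi_0\ge1$. Shrinking $\mathcal O$, we may assume that the sets $\delta_k\mathcal O$ are pairwise disjoint.

Choose a small open ball $U$ such that $\Gamma(2U)\subset\mathcal O$ and $\xi(u)=\nabla\psi(u)$ is a diffeomorphism on $2U$. For a small $c_1>0$, the conditions $\supp f\subset\delta_k\B(0,c_1)$ and $z\in\delta_k(\Gamma(U)+\B(0,c_1))$ imply
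\[
z\in\delta_k\mathcal O,\qquad \mu_k*f(z)=\int_{2U}f(z-\delta_k\Gamma(u))\chi_0(u)\,du. \tag{4.1}
\]

For a bump $\nu$ put $\nu^s(y)=s^{1-d}\nu(y/s)$, so that $\int\nu^s=s$. Use coordinates $z=R\Gamma(v)+st\,e_d$, in which $dz=R^{d-1}s\,dv\,dt$. The substitution $u=v-sw'/R$ gives
\[
\int\nu^s(z-R\Gamma(u))a(u)\,du
=R^{1-d}\int\nu\Big(w',\,t+\xi(v)\cdot w'+O\big(\tfrac{s|w'|^2}R\big)\Big)a\big(v-\tfrac{sw'}R\big)\,dw'. \tag{4.2}
\]
For continuous $a$ this tends to $R^{1-d}a(v)\nu_{\xi(v)}(t)$ as $s\to0$.

\section{The counterexample for nonisotropic dilations}

We prove Theorem 1.3. Let $a_1<a_2$ be real parts of eigenvalues of $P$. Let $e,e^*$ be the real parts of corresponding eigenvectors, normalized to be unit vectors. They are linearly independent.

The functions $\xi\mapsto\ell_\xi(e)$ and $\xi\mapsto\ell_\xi(e^*)$ are affine and not proportional. After replacing $U$ by a smaller ball, and possibly $e$ by $-e$, we may therefore assume that on $U$
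\[
|\ell_{\xi(v)}(e^*)|\approx1,\qquad q(v):=-\frac{\ell_{\xi(v)}(e)}{\ell_{\xi(v)}(e^*)}\approx1,
\]
and that a fixed directional derivative of $q$ is bounded away from zero.

Let $\mathcal K$ be the set of $k$ for which $2^{ka_1}\delta_{-k}e$ and $2^{ka_2}\delta_{-k}e^*$ are within a small fixed distance of $e$ and $e^*$, respectively. It contains the return times of a rotation of the two-torus to a neighborhood of the identity, so it has bounded gaps. For $k\in\mathcal K$ and $v\in U$ put
\[
\ell^{k,v}(w)=\frac{\ell_{\xi(v)}(\delta_{-k}w)}{\ell_{\xi(v)}(\delta_{-k}e^*)},\qquad T_k=2^{k(a_2-a_1)}.
\]
The denominator has size $2^{-ka_2}$. We have $-\ell^{k,v}(e)=T_kq_k(v)$, where $q_k$ is close to $q$ in $C^1$. In particular, the image of $dv$ under $q_k$ has a uniformly bounded density. For $k\ge1$ we also have $|\ell^{k,v}|\le2^{Ck}$.

Let $\tau=\operatorname{trace}P$ and $\beta=(\tau-a_2)/(a_2-a_1)>0$. Let $n$ be large. Take $\nu$ from Lemma 4.1 with
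\[
t_j=j^{1/(1+\beta)},\qquad\gamma_j=t_j^{-\beta},\qquad N=2^{C_3n},
\]
where $C_3$ is a large integer. Let $k\in\mathcal K\cap[n/2,n]$. The numbers $T_kq_k(v)$ lie in an interval $J=[T_k/C,CT_k]$ and correspond to indices $j\approx T_k^{1+\beta}\ll N$. Since $\gamma_j/t_j=1/j$, the lemma gives
\begin{gather*}
|\supp\nu_{\ell^{k,v}}|\lc T_k^{-\beta},\\
\int_U\|\nu_{\ell^{k,v}}\|_2^2\,dv\lc T_k^{-1}\int_J\mathcal E\lc T_k^{-1}(T_k^{1+\beta}+\log N)\lc T_k^\beta .
\end{gather*}

Put $\nu^{(k)}=2^{k\tau}\nu\circ\delta_k$ and $h_k(v,t)=\nu^{(k)}_{\xi(v)}(t)$. Thus $h_k(v,\cdot)$ is the probability density obtained from $\nu_{\ell^{k,v}}$ by a dilation of size $2^{-ka_2}$. As $2^{ka_2}T_k^\beta=2^{k\tau}$, we get
\[
|\supp h_k(v,\cdot)|\lc2^{-k\tau},\qquad\int_U\!\int h_k^2\,dt\,dv\lc2^{k\tau}.
\]
By the first bound, for a small $c>0$ the set $E_k=\{(v,t):h_k>2c\,2^{k\tau}\}$ carries at least half of the integral of $h_k$. By the second bound and the Cauchy--Schwarz inequality, $|E_k|\gtrsim2^{-k\tau}$.

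The functions $\nu^{(k)}$ are supported in a fixed ball and have $C^1$ norm at most $2^{CN}$. Take $f=\nu^s$ with $s=2^{-C'N}$ and $C'$ large. Since $f\circ\delta_k=2^{-k\tau}(\nu^{(k)})^s$, formulas (4.1) and (4.2) give, for $(v,t)\in E_k$,
\[
\mu_k*f\big(\delta_k(\Gamma(v)+st\,e_d)\big)=2^{-k\tau}\big(\chi_0(v)h_k(v,t)+O(s2^{CN})\big).
\]
So $|\mu_k*f|>c$ on a subset of $\delta_k\mathcal O$ of measure $2^{k\tau}s|E_k|\gtrsim s$. These subsets are disjoint for different $k$. Consequently
\[
|\{\M f>c\}|\gtrsim n\|f\|_1,\qquad\|f\|_\infty\le2^{C''2^{C_3n}}. \tag{5.1}
\]
Suppose that $\M$ is of weak type $\Phi(L)$ with constant $C$. Since $\Phi(t)/t$ is nondecreasing, (5.1) gives $\Phi(t)/t\gtrsim n$ for all $t\ge C\|f\|_\infty/c$. Given a large $t$, we may choose $n\approx\log\log t$. This proves Theorem 1.3. \qed

\section{The counterexample for isotropic dilations}

We prove Theorem 1.2. Let $P=\kappa I$, $R_k=2^{\kappa k}$ and $b=2^{\kappa(d-1)}$, so that $R_k^{d-1}=b^k$. For Borel functions $g\ge0$ on $\R^d\times U$ put
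\[
A_kg(z)=\int_Ug(z-R_k\Gamma(u),u)\,du,\qquad\G(g)=\sum_{k\ge k_1}|\{A_kg>1\}|,
\]
where $k_1\ge0$ satisfies $c_1R_{k_1}\ge1$. Note that $\|A_kg\|_1=\|g\|_1$.

Call $(f,g)$ \emph{admissible} if $f$ is a bump supported in the open unit ball and $0\le g(y,u)\le f(y)$. By (4.1) we then have
\[
|\{\M f>1\}|\ge\G(g),\qquad\|f\|_1=1. \tag{6.1}
\]
So it suffices to make $\G(g)$ arbitrarily large. Fix $n\geq 1$ and put
\[
p_m=b^{-m}\quad(1\le m\le n),\qquad\eta=p_1\cdots p_n,\qquad c_0=b^{-3}/4 .
\]

Here is the plan. Each step concentrates the projections of $f$ in the directions not yet used by $g$, while nearly preserving the averages $A_kg$ already obtained. A fraction $\eta$ of the unused part is then added to $g$, and it serves $n$ new radii at once. A step thus gains about $n\eta$ at a cost of about $\eta$, and about $1/\eta$ steps are possible.

\begin{lemma}
Let $g\geq0$ be bounded with bounded support, and let $k(1),\dots,k(n)$ be distinct integers. Suppose that $A_{k(m)}g\ge bp_m/\eta$ on sets $Z_m^0$ of finite measure. Then there are $0\le g'\le g$ and $Z_m\subset Z_m^0$ with
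\[
\|g'\|_1\le2\eta\|g\|_1,\qquad|Z_m|\ge\tfrac12p_m|Z^0_m|,\qquad A_{k(m)}g'>1\text{ on }Z_m .
\]
\end{lemma}

\begin{proof}
Let $\theta_m$ be the $1$-periodic extension of $\one_{[0,p_m)}$. Using the first coordinates of $y$ and $u$, put
\[
g^\lambda(y,u)=g(y,u)\prod_{m=1}^n\theta_m\big(\lambda^m(y_1+R_{k(m)}u_1)\big).
\]
In the integral for $A_{k(m)}g^\lambda(z)$, the $m$th factor is the constant $\theta_m(\lambda^mz_1)$. The $j$th factor, $j\ne m$, is
\[
\theta_j\big(\lambda^j(z_1+(R_{k(j)}-R_{k(m)})u_1)\big).
\]
As $\lambda\to\infty$, the product of these other factors tends weak* in $L^\infty(du)$ to $\eta/p_m$. To see this, approximate each $\theta_j$ by its Fej\'er means. Every nontrivial combination of the frequencies tends to infinity, so the Riemann--Lebesgue lemma applies. Thus, for every $z$,
\[
A_{k(m)}g^\lambda(z)=\theta_m(\lambda^mz_1)\big((\eta/p_m)A_{k(m)}g(z)+o(1)\big).
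\]
In the same way $\|g^\lambda\|_1\to\eta\|g\|_1$ and $\int_{Z^0_m}\theta_m(\lambda^mz_1)\,dz\to p_m|Z_m^0|$. Since $b>1$, Egorov's theorem shows that $g'=g^\lambda$ works for large $\lambda$.
\end{proof}

We need a version of (4.2) with weights. For a bump $\nu$ and a bounded Borel function $a\geq0$ on $U\times\R$, put
\[
g^{s}_a(y,u)=\nu^s(y)\,a(u,\ell_{\xi(u)}(y/s)).
\]
Then $\|g_a^s\|_1=s\iint a(v,t)\nu_{\xi(v)}(t)\,dt\,dv$. For each fixed $k$, as $s\to0$,
\[
b^kA_kg^s_a(R_k\Gamma(v)+st\,e_d)\longrightarrow a(v,t)\nu_{\xi(v)}(t)\quad\text{in }L^2(dv\,dt). \tag{6.2}
\]
For continuous $a$ with compact support in $U\times\R$, this follows from the substitution in (4.2). The general case follows by approximation. Indeed, both sides are linear in $a$, are bounded by $C\|a\|_\infty$, vanish off a fixed compact set, and have $L^1$ norm at most $\iint|a|\nu_{\xi(v)}$.

\begin{lemma}
Let $G\subset U$ be a Borel set and $k_0\ge k_1$. For all sufficiently small $\eps>0$ there are a bump $\nu$ and $G'\subset G$, with $|G\setminus G'|\le\eps$, such that the following hold for all sufficiently small $s$.

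(i) $\|A_k[\nu^s\otimes\one_{G'}]\|_2^2\le C\eps s$ for $k_1\le k\le k_0$.

(ii) There are $0\le g\le\nu^s\otimes\one_{U\setminus G}$ with $\|g\|_1\le2\eta s|U|$, and finitely many sets $Z_k$, $k>k_0$, such that $A_kg>1$ on $Z_k$ and
\[
\sum_k|Z_k|\ge c_0n\eta s\,(|U\setminus G|-C\sqrt\eps).
\]
Each line parallel to $e_d$ meets $Z_k$ in length at most $\eps s$.

The constant $C$ depends only on $U$ and $b$.
\end{lemma}

\begin{proof}
Apply Proposition 4.2 to $\xi(U\setminus G)$. We get a bump $\nu$ and a Borel set $\mathcal N\subset U$, $|\mathcal N|\le\eps$, with
\[
\|\nu_{\xi(v)}\|_2^2\le\eps\ \text{ on }G':=G\setminus\mathcal N,\qquad
|\supp\nu_{\xi(v)}|\le\eps\ \text{ on }U':=U\setminus(G\cup\mathcal N).
\]
Part (i) follows from (6.2) and $dz=b^ks\,dv\,dt$.

For the integers $j$ with $b^j\ge\eps^{-1/2}$, put
\[
E_j=\{(v,t):v\in U',\ b^j\le\nu_{\xi(v)}(t)<b^{j+1}\},\qquad M_j=\iint_{E_j}\nu_{\xi(v)}(t)\,dt\,dv .
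\]
Only finitely many $E_j$ are nonempty. The support bound gives $\sum_jM_j\ge|U\setminus G|-C\sqrt\eps$. Let $g_j=g^s_a$ with $a=\one_{E_j}$, so that $\sum_jg_j\le\nu^s\otimes\one_{U\setminus G}$.

Define the integer $J$ by $b^J=b^2/\eta$, and put $k(j,m)=j-J+m$ for $1\le m\le n$. These numbers exceed $k_0$ if $\eps$ is small. For $k=k(j,m)$ we have $b^{-k}\nu_{\xi(v)}(t)\ge b^{J-m}$ on $E_j$. So, by (6.2), for small $s$ we have
\[
A_kg_j\ge b^{J-m-1}=bp_m/\eta
\]
on a set $Z^0_{j,m}\subset\{R_k\Gamma(v)+st\,e_d:(v,t)\in E_j\}$ of measure at least $b^ks|E_j|/2$. Lemma 6.1 yields $g_j'\le g_j$ and sets $Z_{j,m}\subset Z^0_{j,m}$ with
\[
|Z_{j,m}|\ge\tfrac14b^{-m}b^{j-J+m}s|E_j|\ge c_0\eta sM_j .
\]
Put $g=\sum_jg_j'$, and let $Z_k$ be the union of the $Z_{j,m}$ with $k(j,m)=k$. This union is disjoint, because the $E_j$ are. Summing over $j$ and $m$ gives the lower bound in (ii). The assertion about lines follows from $|\supp\nu_{\xi(v)}|\le\eps$.
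\end{proof}

Set $\mathcal W(g)=\G(g)-\frac18c_0n\|g\|_1$.

\begin{proposition}
If $(f,g)$ is admissible and $\|g\|_1\le|U|/2$, then there is an admissible pair $(\tilde f,\tilde g)$ with
\[
\mathcal W(\tilde g)\ge\mathcal W(g)+\tfrac18c_0n\eta|U| .
\]
\end{proposition}

\begin{proof}
Since $A_k[f\otimes\one_U]\lc b^{-k}\|f\|_\infty$, we can fix $k_0\geq k_1$ such that this function is at most $1$ for $k>k_0$. We shall use that $h\mapsto|\{h>1\}|$ is lower semicontinuous on $L^1$.

\emph{Simplifying $g$.} Write $g=fa$ with $0\le a\le1$. Approximate $a$ in $L^1(f\,dy\,du)$ by a function $\sum_Q\one_Q(y)a_Q(u)$, with $0\le a_Q\le1$ and finitely many disjoint cubes $Q$ covering $\supp f$. Then approximate each $a_Q$ weak* by the indicator function of a set $G_Q\subset U$. By dominated convergence, these changes have an arbitrarily small effect on $\|g\|_1$, and on $A_kg$ in $L^1$ for $k_1\le k\le k_0$. Up to arbitrarily small losses we may therefore assume
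\[
g=\sum_Qf\one_Q\otimes\one_{G_Q},\qquad\|g\|_1=\sum_Qf_Q|G_Q|,\qquad f_Q:=\int_Qf .
\]

\emph{A random rearrangement.} Apply Lemma 6.2 to each $G_Q$, with a common $\eps$ and with $s=1/M$ for a large integer $M$. This gives $\nu_Q$, $G_Q'$, $g_Q$ and $Z_{k,Q}$. Choose $y_1,\dots,y_M$ independently with density $f$, and let $Q_i$ be the cube containing $y_i$. Define
\begin{gather*}
\tilde f(y)=\sum_i\nu^s_{Q_i}(y-y_i),\qquad
g_{\rm old}(y,u)=\sum_i\nu^s_{Q_i}(y-y_i)\one_{G'_{Q_i}}(u),\\
\tilde g(y,u)=g_{\rm old}(y,u)+\sum_ig_{Q_i}(y-y_i,u).
\end{gather*}
For small $s$ the pair $(\tilde f,\tilde g)$ is admissible, and
\[
\E\|\tilde g\|_1\le\|g\|_1+2\eta|U|. \tag{6.3}
\]
Below, $o(1)$ refers to taking first $\eps$ small and then $s$ small.

\emph{The old radii.} Let $k_1\le k\le k_0$. We have
\[
\E g_{\rm old}=\sum_Q\big((f\one_Q)*s^{-1}\nu_Q^s\big)\otimes\one_{G_Q'},
\]
so $\|\E g_{\rm old}-g\|_1=o(1)$. By independence and Lemma 6.2 (i),
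\[
\E\|A_kg_{\rm old}-\E A_kg_{\rm old}\|_2^2\le CM\eps s=C\eps .
\]
These functions are supported in a ball depending only on $k_0$ and $\Gamma(U)$. Hence $\E\|A_kg_{\rm old}-A_kg\|_1=o(1)$, and
\[
\E\sum_{k=k_1}^{k_0}|\{A_k\tilde g>1\}|\ge\G(g)-o(1). \tag{6.4}
\]

\emph{The new radii.} For $k>k_0$ we have $A_k\tilde g>1$ on $\bigcup_i(y_i+Z_{k,Q_i})$. Let $\pi_k(z)$ be the probability that $z\in y_1+Z_{k,Q_1}$. The bound on sections in Lemma 6.2 (ii) gives
\[
\pi_k(z)\le\|f\|_\infty\sum_Q|Q\cap(z-Z_{k,Q})|\le C'\eps s,
\]
where $C'$ depends only on $f$ and the cubes. So $z$ lies in the union with probability at least $M\pi_k(z)(1-C'\eps)$. Integrating in $z$ and summing over $k$ gives
\[
\E\sum_{k>k_0}|\{A_k\tilde g>1\}|\ge(1-C'\eps)M\sum_Qf_Q\sum_k|Z_{k,Q}|
\ge c_0n\eta(|U|-\|g\|_1)-o(1). \tag{6.5}
\]
By (6.3), (6.4) and (6.5),
\[
\E\mathcal W(\tilde g)\ge\mathcal W(g)+(\tfrac12-\tfrac14)c_0n\eta|U|-o(1).
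\]
Some realization therefore has the required property.
\end{proof}

To prove Theorem 1.2, start with $g=0$ and apply the proposition as long as $\|g\|_1\le|U|/2$. Throughout, $\mathcal W(g)\ge0$. If the process stops, then $\G(g)\ge c_0n|U|/16$. If it does not, then $\G(g)\ge\mathcal W(g)$ reaches this value after finitely many steps. By (6.1) there is thus a bump $f$ with
\[
|\{\M f>1\}|\ge\frac{c_0|U|}{16}\,n\,\|f\|_1 .
\]
Since $n$ is arbitrary and $c_0$ and $U$ do not depend on it, the theorem follows. \qed

\section{Singular Radon transforms and pointwise divergence}

We prove Corollary 1.4. For (i), let $\mu'$ be the kernel of $T$ multiplied by a smooth cutoff equal to $1$ near the given point $x_0$. Carry out the construction of \S5 or \S6 for $\mu'$ near $x_0$. The kernel of $T$ is invariant under each $\delta_k$. So, if $U$ and $c_1$ are small, then $Tf(z)=\mu'_k*f(z)$ for all $f$ and $z$ as in (4.1). These are the only values used in \S\S5--6, and the same lower bounds hold for $Tf$.

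For (ii) we use the random translation argument of Stein \cite{S}. For every $C$, our examples provide $0\le f\in C_0^\infty$ and a bounded set $E$ with $|E|>\int\Phi(Cf)$, such that $\max_k\mu_k*f>1$ on $E$ for a finite range of $k$. Take $C=m2^m$, multiply $f$ by $m$, and dilate. We obtain $f_m\ge0$ and a set $E_m$ of positive measure, with $\supp f_m$ and $E_m$ of diameter less than $1$, such that
\[
\sup_{k\le-m}\mu_k*f_m>m\ \text{ on }E_m,\qquad\int\Phi(f_m)\le2^{-m}|E_m| .
\]
For each $m$ take $\lceil1/|E_m|\rceil$ independent uniform translates of $f_m$ on $\R^d/\mathbb Z^d$. Let $f$ be the supremum of all these functions, regarded as a periodic function on $\R^d$. Then
\[
\int_{[0,1]^d}\Phi(f)\le\sum_m2^{1-m}<\infty .
\]
A given point lies in one of the corresponding translates of $E_m$ with probability at least $1-1/e$, independently for different $m$. By the Borel--Cantelli lemma and Fubini's theorem, for some choice of translates almost every point does so for infinitely many $m$. At such points $\limsup_{k\to-\infty}\mu_k*f=\infty$. \qed

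\begin{thebibliography}{99}
\bibitem{Ca} C. P. Calder\'on, \emph{Lacunary spherical means}, Illinois J. Math. 23 (1979), 476--484.
\bibitem{CHW} X. Cen, G. Hong and X. Wu, \emph{Disproof of Wright's Problems 14 and 15 on lacunary maximal functions}, arXiv:2610.23563.
\bibitem{Ch} M. Christ, \emph{Weak type $(1,1)$ bounds for rough operators}, Ann. of Math. 128 (1988), 19--42.
\bibitem{CS} M. Christ and E. M. Stein, \emph{A remark on singular Calder\'on--Zygmund theory}, Proc. Amer. Math. Soc. 99 (1987), 71--75.
\bibitem{CK} L. Cladek and B. Krause, \emph{Improved endpoint bounds for the lacunary spherical maximal operator}, Anal. PDE 17 (2024), 2011--2032.
\bibitem{D} R. O. Davies, \emph{On accessibility of plane sets and differentiation of functions of two real variables}, Proc. Cambridge Philos. Soc. 48 (1952), 215--232.
\bibitem{F} K. J. Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc. London Math. Soc. 53 (1986), 48--64.
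\bibitem{K} U. Keich, \emph{On $L^p$ bounds for Kakeya maximal functions and the Minkowski dimension in $\R^2$}, Bull. London Math. Soc. 31 (1999), 213--221.
\bibitem{LLWW} S. Lee, J. Li, C. Wen and L. Wu, \emph{Failure of the $H^1\times H^1\to L^{1/2,\infty}$ estimate for the lacunary bilinear spherical maximal function}, arXiv:2610.40100.
\bibitem{M} P. Mattila, \emph{Smooth maps, null-sets for integralgeometric measure and analytic capacity}, Ann. of Math. 123 (1986), 303--309.
\bibitem{RS} J. Roos and A. Seeger, \emph{Problems on spherical maximal functions}, arXiv:2511.11283.
\bibitem{STW} A. Seeger, T. Tao and J. Wright, \emph{Singular maximal functions and Radon transforms near $L^1$}, Amer. J. Math. 126 (2004), 607--647.
\bibitem{S} E. M. Stein, \emph{On limits of sequences of operators}, Ann. of Math. 74 (1961), 140--170.
\bibitem{SW} E. M. Stein and S. Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. 84 (1978), 1239--1295.
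\bibitem{Z} X. Zhou, \emph{Fourier decay and endpoint estimates for lacunary maximal operators}, arXiv:2610.21197.
\end{thebibliography}

\end{document}
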